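\documentclass[10pt, a4paper]{article}
\usepackage{titlesec}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{enumerate}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\sph}{\widehat{\mathbb{C}}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}(\Omega)}
\newcommand{\HO}{H^\infty(\Omega)}
\newcommand{\z}{\zeta}
\newcommand{\e}{\varepsilon}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\titleformat{\section}{\normalfont\scshape\centering}{\thesection}{1em}{}
\titleformat{\subsection}[runin]{\bfseries\scshape}{\thesubsection}{0.5em}{}

\begin{document}
\title{\textbf{The theorems of Havin--Mooney and Ando for arbitrary planar domains}}
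\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every open set $\Omega$ in the plane, the predual of $\HO$ is weakly sequentially complete and unique.
\end{abstract}

\section{Introduction}

Let $\Omega$ be a non-empty open subset of $\CC$, and let $\HO$ be the space of bounded analytic functions on $\Omega$. A functional on $\HO$ is called \textit{normal} if it has the form
$$\phi(f)=\int_\Omega fw\,dA,\qquad w\in L^1(\Omega),$$
where $dA$ is area measure. The normal functionals form a Banach space $\N$ whose dual is $\HO$. On bounded sets, the resulting weak-* topology is that of pointwise, or equivalently locally uniform, convergence in $\Omega$ (see \cite{rubelshields}).

For the unit disk, $\N$ is the space $L^1/H^1_0$. Mooney \cite{mooney} and Havin \cite{havin} proved that this space is weakly sequentially complete, and Ando \cite{ando} proved that it is the only isometric predual of $H^\infty$. Godefroy and Talagrand \cite{gt} later isolated a condition, property (X), which implies both conclusions.

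Extensions to other domains have followed two routes. The first uses peak functions, as in the disk. It works when the representing measures of a point form a weakly compact set \cite{barbeykonig}, and so covers finitely connected domains. Its abstract form is Pfitzner's theorem \cite{pfitzner} that a separable space which is an $L$-summand in its bidual has property (X). The second route is due to Bourgain \cite{bourgain} and was developed by Saccone \cite{saccone}. It gives weak sequential completeness of the dual of the algebra $A(\Omega)$ of analytic functions continuous up to the boundary. The conclusion passes to $\N$ if every function in $\HO$ is a bounded pointwise limit of functions in $A(\Omega)$.

Both routes restrict the domain. For example, if the complement of $\Omega$ is a Cantor set of positive length on a line, then $\HO$ is infinite-dimensional while $A(\Omega)$ consists of constants. Whether the theorems of Havin--Mooney and Ando hold for every planar domain has, to our knowledge, remained open. We show that they do.

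\begin{thm}\label{main}
Let $\Omega\subset\CC$ be open. A bounded linear functional $\phi$ on $\HO$ is normal if and only if
\begin{equation}\label{additive}
\phi\Big(\sum_{n=1}^\infty f_n\Big)=\sum_{n=1}^\infty\phi(f_n)\quad\text{whenever } f_n\in\HO,\ \ \sup_{\Omega}\sum_{n=1}^\infty|f_n|<\infty .
\end{equation}
\end{thm}

\noindent The series in \eqref{additive} are summed pointwise. They are exactly the weakly unconditionally Cauchy series in $\HO$, so the theorem says that $\N$ has property (X).

\begin{cor}\label{corollary}
Let $\Omega\subset\CC$ be open.
\begin{enumerate}[(i)]
\item If $\phi_n\in\N$ and $\phi(f)=\lim_n\phi_n(f)$ exists for all $f\in\HO$, then $\phi\in\N$. That is, $\N$ is weakly sequentially complete.
\item Every linear isometry of $\HO$ onto a dual Banach space is weak-* continuous, so $\N$ is the only isometric predual of $\HO$. This remains true if $\N$ is given an equivalent norm and $\HO$ the dual norm.
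\end{enumerate}
\end{cor}

The last part of the proof also applies in several variables. In the following setting part (i) is known from \cite{bourgain,saccone}, but we have not seen property (X) recorded.

\begin{thm}\label{several}
Theorem \ref{main} and Corollary \ref{corollary} hold for bounded strictly pseudoconvex domains in $\CC^n$ with smooth boundary.
\end{thm}

Our method comes from the proof by Aleman and Malman \cite{am}, which builds on work of Aleksandrov \cite{aleksandrov}, that disk algebra functions are dense in de Branges--Rovnyak spaces. They realize the space as a set of pairs and require continuity of the first coordinate only. On the dual side they control weak-* limits of Cauchy transforms by Ces\`aro means and the Khintchin--Ostrowski theorem. We apply this to the pair formed by the values of a function on one side of a curve and its jump across the curve. In the example above no non-constant function is continuous, but approximate continuity from one side can be achieved (Lemma \ref{onesided}), and this is enough. Theorems of Tolsa and L\'eger reduce a general domain to this situation. We finish with a cutoff argument in the spirit of \cite{bourgain}.

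Lemma \ref{onesided} is related to results of Khrushchev \cite{khrushchev} and Wolff \cite{wolff} on the circle, and the connection between convergence in measure and the Havin--Mooney theorem goes back to Godefroy \cite{godefroy}. Section 2 collects the tools, and the proofs of the results above are in Section 3.

\section{Preliminaries}

After a M\"obius transformation we may assume that $\Omega=\sph\setminus E$, where $\sph$ is the Riemann sphere and $E\subset\CC$ is compact. We write $\|\cdot\|$ for the essential supremum of a function and for the total variation of a measure. Constants implicit in $\lesssim$ and $\approx$ are absolute.

\subsection{Localization.} The Cauchy transform $\Ca\mu(z)=\int(z-\z)^{-1}d\mu(\z)$ of a compactly supported measure satisfies $\dbar\Ca\mu=\pi\mu$. For $g\in L^\infty(\CC)$ and $\chi\in C_c^\infty(\CC)$, Vitushkin's operator is
$$T_\chi g=\chi g-\tfrac1\pi\,\Ca(g\,\dbar\chi\,dA).$$
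This function vanishes at $\infty$ and satisfies $\dbar T_\chi g=\chi\dbar g$. If $\chi$ is supported in a disk of radius $r$, then $\|T_\chi g\|\lesssim r\|\nabla\chi\|\|g\|$. See \cite[Chapter VIII]{gamelin}. We need the following well-known consequence.

\begin{lemma}\label{hankel}
If $p\in C(\sph)$ and $\{f_n\}$ is a bounded sequence in $\HO$ tending pointwise to $0$, then the distance in $L^\infty(\Omega)$ from $pf_n$ to $\HO$ tends to $0$.
\end{lemma}

\begin{proof}
By subtracting a constant and approximating, we may assume $p\in C_c^\infty(\CC)$. Extend $f_n$ by zero. Then $T_pf_n$ is bounded and analytic in $\Omega$, and H\"older's inequality gives $\|T_pf_n-pf_n\|\le C_p\|f_n\dbar p\|_{L^3}\to0$.
\end{proof}

\subsection{Cauchy integrals on curves.} By a \textit{Lipschitz circle} we mean a positively oriented curve $\Gamma=\{c+e^{\varrho(t)+it}:t\in\mathbb{R}\}$, where $\varrho$ is real, $2\pi$-periodic and $1$-Lipschitz. These are chord-arc curves with an absolute constant, and every $C^1$-arc is covered by countably many of them. Let $G^+$ and $G^-$ be the interior and the exterior of $\Gamma$. Lebesgue spaces on $\Gamma$ are taken with respect to arc length $ds$, and $|I|$ denotes the length of $I\subset\Gamma$. For a measure $\nu$ and functions $k,u$ on $\Gamma$, put
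$$\K\nu(z)=\frac1{2\pi i}\int_\Gamma\frac{d\nu(\z)}{\z-z},\qquad \K k=\K(k\,d\z),\qquad\ip{k}{u}=\int_\Gamma ku\,d\z .$$

We use the following standard facts (see \cite{cmm,david} and \cite[Chapter 10]{duren}). The function $\K\nu$ has nontangential limits $P^\pm\nu$ from $G^\pm$ a.e., and $\K$ maps measures boundedly into the Smirnov space $E^{1/2}(G^+)$. The operators $P^\pm$ are bounded on $L^2$ by an absolute constant, and
\begin{equation}\label{plemelj}
P^+k-P^-k=k,\qquad\ip{P^-k}{u}=-\ip{k}{P^+u},\qquad k,u\in L^2 .
\end{equation}
If $k\in L^2$ and $P^\pm k$ is bounded, then $\K k$ is the bounded harmonic extension of $P^\pm k$ to $G^\pm$. Conversely, a bounded analytic function on $\sph\setminus\Gamma$ which vanishes at $\infty$ is the Cauchy integral of its jump across $\Gamma$.

The Khintchin--Ostrowski theorem \cite{havinjoricke} will be used in the form below. It follows from the version for the disk, applied to $(W_n\circ\varphi)(\varphi')^2\in H^{1/2}$, where $\varphi$ maps the disk conformally onto $G^+$.

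\begin{thm}\label{ko}
Let $\{W_n\}$ be bounded in $E^{1/2}(G^+)$ and converge pointwise in $G^+$ to $W$. If the boundary values of $W_n$ converge a.e.\ on a measurable set $S\subset\Gamma$, then their limit equals the boundary value of $W$ a.e.\ on $S$.
\end{thm}

We also use the theorem of Koml\'os \cite{komlos}: a bounded sequence in $L^1$ has a subsequence such that the Ces\`aro means of every further subsequence converge a.e.\ to an integrable function.

\subsection{Analytic capacity.} For compact $K\subset\CC$, the analytic capacity $\gamma(K)$ is the supremum of $|f'(\infty)|$ over the unit ball of $H^\infty(\sph\setminus K)$. Let $\gamma_+(K)$ be the supremum of $\|\mu\|$ over positive measures on $K$ with $\|\Ca\mu\|\le1$. Define $\alpha_+(K)$ in the same way, with the added requirement that $\Ca\mu$ agree a.e.\ with a continuous function. Let $\Sigma(K)$ be the set of positive measures $\mu$ on $K$ such that $\mu(D(z,r))\le r$ for all disks, and
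$$c^2(\mu):=\iiint\rho(x,y,z)^{-2}\,d\mu(x)\,d\mu(y)\,d\mu(z)\le\|\mu\|,$$
where $\rho(x,y,z)$ is the radius of the circle through $x,y,z$. Finally, put
$$Z_\mu=\Big\{z\in\CC:\lim_{r\to0}\mu(D(z,r))/r=0\Big\}.$$
The next theorem is due to Tolsa \cite{tolsa1,tolsa2}.

\begin{thm}\label{tolsa}
For every compact set $K$,
\begin{gather*}
\gamma(K)\approx\gamma_+(K)\approx\sup\{\|\mu\|:\mu\in\Sigma(K)\},\\
\alpha_+(K)\approx\sup\{\|\mu\|:\mu\in\Sigma(K),\ Z_\mu=\CC\}.
\end{gather*}
\end{thm}

L\'eger's theorem \cite{leger} states that a Borel set $S$ with $\mathcal H^1(S)<\infty$ and $c^2(\mathcal H^1|S)<\infty$ is covered, up to an $\mathcal H^1$-null set, by countably many $C^1$-arcs. Here $\mathcal H^1$ is one-dimensional Hausdorff measure.

\begin{lemma}\label{rectifiable}
If $\mu\in\Sigma(K)$, then $\mu|(\CC\setminus Z_\mu)$ is carried by countably many Lipschitz circles and is absolutely continuous with respect to $\mathcal H^1$.
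\end{lemma}

\begin{proof}
The growth condition gives $\mu\ll\mathcal H^1$. On the set $S_m$ where $\limsup_{r\to0}\mu(D(z,r))/r>1/m$ we have $\mathcal H^1\lesssim m\mu$, by \cite[Theorem 6.9]{mattila}. So L\'eger's theorem applies to each $S_m$.
\end{proof}

\subsection{Two-sided boundary values.}\label{twosided} Fix a finite positive Borel measure $\tau$ on $\sph$. Consider the Borel sets which are covered by countably many Lipschitz circles and on which $\tau\ll\mathcal H^1$. This family is closed under countable unions, so it has a member $R$ of maximal $\tau$-measure. Write $R$ as a disjoint union of Borel sets $R_j$, $j\ge1$, each contained in a Lipschitz circle $\Gamma_j$, and put $R_0=\sph\setminus R$. By maximality, $\tau|R_0$ is singular with respect to arc length on every Lipschitz circle.

Let $\K_j$ and $P_j^\pm$ be the operators associated with $\Gamma_j$. We denote by $\B$ the linear subspace of $L^\infty(\CC)$ consisting of the finite sums
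\begin{equation}\label{decomposition}
g=g_0+\sum_{j=1}^N\K_jh_j
\end{equation}
with the following properties.
\begin{enumerate}[(a)]
\item The function $g_0$ is bounded, is analytic off a compact set $K_0\subset E\cap R_0$, and has an essential limit at $\tau$-a.e.\ point.
\item For $j\ge1$, the function $h_j\in L^\infty(\Gamma_j)$ vanishes off a compact set $K_j\subset E\cap R_j$, and $\K_jh_j$ is bounded.
\end{enumerate}
Every $g\in\B$ is analytic in $\Omega$. Near a point of $R_j$, all terms in \eqref{decomposition} other than the one with index $j$ are analytic. On $R_j$, $j\ge1$, let $g^\pm$ be the nontangential limits of $g$ from the two sides of $\Gamma_j$. On $R_0$, let $g^+=g^-$ be the essential limit of $g$. These are defined $\tau$-a.e.\ and bounded by $\|g\|$, so we obtain a linear map
$$J:\B\to L^1(\tau)\oplus L^1(\tau),\qquad Jg=(g^+,g^-).$$
The sum norm on this direct sum is denoted by $\|\cdot\|_\tau$.

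The function $h_j$ is the jump of $g$ on $R_j$, so it is determined by $g$. We can therefore define the seminorms
$$\beta(g)=\max_{j\geq 1}\|h_j\|,\qquad\omega(g)=\max_{j\geq 1}\,\dist_{L^\infty}\big(P_j^-h_j,C(\Gamma_j)\big).$$
They satisfy
\begin{equation}\label{seminorms}
\beta(g)\le2\|g\|,\qquad\omega(g)\le\|g\|.
\end{equation}
Indeed, $v=g-\K_jh_j$ is analytic in a neighborhood $U$ of $K_j$, and $|P_j^\pm h_j+v|\le\|g\|$ a.e.\ on $\Gamma_j\cap U$. This gives the first inequality. For the second, take $\chi\in C_c(U)$ with $0\le\chi\le1$ and $\chi=1$ near $K_j$, and note that $P_j^-h_j-\chi(P_j^-h_j+v)$ is continuous on $\Gamma_j$.

The next result is obtained by using Tolsa's measures in Vitushkin's approximation scheme \cite[Chapter VIII]{gamelin}. Yang \cite{yang} combines the same tools for uniform approximation.

\begin{prop}\label{density}
There is an absolute constant $C_0$ such that every $f\in\HO$ is the pointwise limit in $\Omega$ of a sequence in $\B$ bounded by $C_0\|f\|$.
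\end{prop}

\begin{proof}
\textit{Step 1. Every compact $F\subset E$ carries a positive measure $\sigma$ with $\Ca\sigma\in\B$, $\|\Ca\sigma\|\le1$ and $\|\sigma\|\gtrsim\gamma(F)$.}

We may assume $\gamma(F)>0$. Choose $\mu\in\Sigma(F)$ with $\|\mu\|\gtrsim\gamma(F)$. If $K\subset F$ is compact and $\mu(K)\ge\|\mu\|/3$, then $\frac12\mu|K\in\Sigma(K)$.

Suppose that $\mu(R_0\cap Z_\mu)\ge\|\mu\|/2$. Then we can take such a $K$ inside $R_0\cap Z_\mu$, and Theorem \ref{tolsa} gives $\alpha_+(K)\gtrsim\gamma(F)$. A nearly extremal measure for $\alpha_+(K)$ has the required properties, since its Cauchy transform satisfies (a).

In the remaining case we use that $\mu|(R_0\setminus Z_\mu)$ is singular with respect to $\tau$, by Lemma \ref{rectifiable}. We can then take $K=K_0\cup\dots\cup K_N$, with compact $K_j\subset F\cap R_j$ and $\tau(K_0)=0$. By Theorem \ref{tolsa}, $\gamma_+(K)\gtrsim\gamma(F)$. Let $\sigma$ be nearly extremal for $\gamma_+(K)$. As the $K_j$ are disjoint, each $\Ca(\sigma|K_j)$ has the form $T_\chi\Ca\sigma$ and is therefore bounded. These functions give a decomposition \eqref{decomposition} of $\Ca\sigma$.

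\medskip
\textit{Step 2. If $F\subset E$ is compact and $u$ is analytic off $F$, with $\|u\|\le1$ and $u(\infty)=0$, then there is $g\in\B$, analytic off $F$, with $\|g\|\lesssim1$ and $u-g=O(z^{-3})$ at $\infty$.}

For $p(z)=p_0+p_1z$ let $\ell_p(u)=\frac1\pi(\dbar u)(p)$. These functionals are the linear combinations of the first two Laurent coefficients at $\infty$, and $\ell_p(\Ca\sigma)=\int p\,d\sigma$. The closure of a balanced convex set $W\subset\CC^2$ lies in $2W$. By separation in $\CC^2$, it is thus enough to find, for each $p$, a function $g\in\B$ analytic off $F$ with $g(\infty)=0$, $\|g\|\lesssim1$ and $|\ell_p(u)|\lesssim|\ell_p(g)|$. For constant $p$ this is Step 1, so let $p(z)=z-w$.

Take a Whitney covering of $\CC\setminus\{w\}$ by closed disks $D_i$ of radius $r_i$, centered at distance $4r_i$ from $w$. We arrange that the radii are powers of $2$, each occurring a bounded number of times, so that the doubled disks $2D_i$ have bounded overlap. Let $\{\chi_i\}$ be a subordinate smooth partition of unity with $\|\nabla\chi_i\|\lesssim1/r_i$. Keep the disks which meet $F$, list them by non-increasing radius, and put $\gamma_i=\gamma(F\cap D_i)\le r_i$.

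If $\chi$ is supported in $D(w,r)$ and $\|\nabla\chi\|\lesssim1/r$, then $|(\dbar u)(p\chi)|\lesssim r^2$. Hence $\ell_p(u)=\sum_i(T_{p\chi_i}u)'(\infty)$. Since $T_{p\chi_i}u$ is analytic off $F\cap D_i$ and has norm $\lesssim r_i$, we get
$$|\ell_p(u)|\lesssim\sum_ir_i\gamma_i .$$
There is an index $N$ such that
$$\sum_{i\le N}\gamma_i/r_i\le2,\qquad\sum_ir_i\gamma_i\lesssim\sum_{i\le N}r_i\gamma_i .$$
If all partial sums of $\sum\gamma_i/r_i$ are less than $1$, any sufficiently long initial segment will do. Otherwise let $N$ be the first index at which the partial sum reaches $1$, and observe that $\sum_{i>N}r_i\gamma_i\lesssim r_N^2\le\sum_{i\le N}r_i\gamma_i$.

Let $\sigma_i$ be given by Step 1 for $F\cap D_i$. By positivity, $|\int p\,d\sigma_i|\ge3r_i\|\sigma_i\|\gtrsim r_i\gamma_i$. For suitable unimodular $\lambda_i$, the function $g=\sum_{i\le N}\lambda_i\Ca\sigma_i$ thus satisfies $|\ell_p(u)|\lesssim|\ell_p(g)|$. Moreover $\|g\|\lesssim1$, because $|\Ca\sigma_i|\le1$ a.e.\ and $|\Ca\sigma_i|\le\gamma_i/r_i$ off $2D_i$.

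\medskip
\textit{Step 3.} Let $\|f\|\le1$ and extend $f$ by zero. For $\delta>0$, take a smooth partition of unity $\{\chi_i\}$ with $\|\nabla\chi_i\|\lesssim1/\delta$, subordinate to the disks of radius $\delta$ centered at the points $z_i\in\delta\mathbb Z^2$. Then $f=f(\infty)+\sum T_{\chi_i}f$, summed over the disks which meet $E$. Step 2 and the Schwarz lemma give $g_i\in\B$ with
$$|T_{\chi_i}f(z)-g_i(z)|\lesssim\min\big(1,\delta^3|z-z_i|^{-3}\big).$$
Summing over $i$, we find that $f(\infty)+\sum g_i\in\B$ differs from $f$ by at most an absolute multiple of $\min(1,\delta/\dist(z,E))$. Now let $\delta\to0$.
\end{proof}

\section{Proof of the main result}

We begin on a single Lipschitz circle $\Gamma$. In the first two lemmas, $h$ is a Borel function on $\Gamma$ and $q_0\in C(\Gamma)$, with
\begin{equation}\label{hypothesis}
|h|\le1,\qquad\|P^-h-q_0\|\le1 .
\end{equation}
The first lemma is a substitute, valid for measures, for the second identity in \eqref{plemelj}.

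\begin{lemma}\label{pairing}
There is an absolute constant $M$ such that, for every measure $\nu$ on $\Gamma$ with $hP^+\nu\in L^1$,
$$\Big|\ip{h}{P^+\nu}+\int q_0\,d\nu\Big|\le M\|\nu\| .$$
\end{lemma}

\begin{proof}
The Calder\'on--Zygmund decomposition at a height $t>\|\nu\|/|\Gamma|$ gives disjoint arcs $I_i$ with $\sum|I_i|\le\|\nu\|/t$, and a splitting $\nu=u\,d\z+\sigma$ with $\sigma=\sum\sigma_i$. Here $|u|\le2t$, $\|u\|_1\le\|\nu\|$, each $\sigma_i$ is carried by $I_i$, $\sigma_i(I_i)=0$, and $\sum\|\sigma_i\|\le2\|\nu\|$.

Pick $\z_i\in I_i$ and let $U=\Gamma\cap\bigcup D(\z_i,2|I_i|)$, so that $|U|\lesssim\|\nu\|/t$. The cancellation of the $\sigma_i$ gives
$$|\K\sigma(z)|\lesssim\sum_i\frac{\|\sigma_i\|\,|I_i|}{|\z-\z_i|^2}\qquad\text{if }\z\in\Gamma\setminus U,\quad|z-\z|\le2\dist(z,\Gamma).$$
Hence $\int_{\Gamma\setminus U}|P^+\sigma|\,ds\lesssim\|\nu\|$. Also $\int_U|P^+u|\,ds\lesssim|U|^{1/2}\|u\|_2\lesssim\|\nu\|$. By \eqref{plemelj} and \eqref{hypothesis} we have $|\ip{h}{P^+u}+\ip{q_0}{u}|\le\|\nu\|$. Together these estimates give
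$$\Big|\int_{\Gamma\setminus U}hP^+\nu\,d\z+\ip{q_0}{u}\Big|\lesssim\|\nu\| .$$
Let $t\to\infty$. The integral tends to $\ip{h}{P^+\nu}$ because $|U|\to0$. Since $q_0$ is uniformly continuous, $\int q_0\,d\sigma\to0$, and so $\ip{q_0}{u}\to\int q_0\,d\nu$.
\end{proof}

The next lemma is where the duality argument of \cite{am} enters.

\begin{lemma}\label{onesided}
For $0<\e\le1$ there exist a compact set $F\subset\Gamma$ with $h|F$ continuous, a measurable function $\psi$ vanishing off $F$ with $\dist(\psi,[0,1])\le\e$, and a function $q\in C(\Gamma)$ with $\|q\|\le M$, such that $k=\psi h$ satisfies
$$\|k-h\|_2\le\e,\qquad\|P^-k-q_0-q\|\le\e .$$
\end{lemma}

\begin{proof}
By Lusin's theorem there are increasing compact sets $F_n$, whose union has full measure, such that $h|F_n$ is continuous. Let $S_n\subset L^2\oplus L^2$ be the set of pairs
$$\big(\psi h-h+d,\ \ q_0+q+e-P^-(\psi h)\big),$$
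where $\psi=0$ off $F_n$, $\dist(\psi,[0,1])\le\e$, $\|d\|_2\le\e$, $\|e\|\le\e$, and $q$ is $n$-Lipschitz with $\|q\|\le M$. This set is convex and weakly compact. It suffices to show that $0\in S_n$ for some $n$.

Assume the contrary. For each $n$ there are then $v_n,u_n\in L^2$ with $\|v_n\|_2+\|u_n\|_1=1$, such that $\Re(\ip{x}{v_n}+\ip{x'}{u_n})\le0$ for all $(x,x')\in S_n$. Put
$$\Phi(w)=\max(\Re w,0)+\e|w|,\qquad y_n=1_{F_n}h\,(v_n+P^+u_n)\frac{d\z}{ds}.$$
Using \eqref{plemelj} and maximizing over $\psi$, $d$ and $e$, we obtain
\begin{equation}\label{separation}
\int\Phi(y_n)\,ds+\Re\ip{q_0+q}{u_n}+\e\le\Re\ip{h}{v_n}
\end{equation}
for every $n$-Lipschitz $q$ with $\|q\|\le M$. In particular $\{y_n\}$ is bounded in $L^1$.

Pass to a subsequence along which $v_n\to v$ weakly in $L^2$ and $u_n\,d\z\to\nu$ weak-* as measures. By the theorem of Koml\'os, we may also assume that the Ces\`aro means $\tilde y_n$ converge a.e.\ to some $y\in L^1$, and that the Ces\`aro means $\tilde v_n$ converge a.e., necessarily to $v$. Almost every point lies in all but finitely many $F_n$. For the Ces\`aro means $\tilde u_n$, it follows that $P^+\tilde u_n$ converges a.e.\ on $\{h\ne0\}$. The functions $\K\tilde u_n$ are bounded in $E^{1/2}(G^+)$ and tend pointwise to $\K\nu$. Theorem \ref{ko} identifies the limit, and we get
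$$y=h\,(v+P^+\nu)\frac{d\z}{ds}\quad\text{a.e.}$$
In particular $hP^+\nu\in L^1$.

Fix a Lipschitz function $q$ with $\|q\|\le M$. Then \eqref{separation} holds for all large $n$. Averaging, and using the convexity of $\Phi$ and Fatou's lemma, we find
$$\int\Phi(y)\,ds+\Re\int(q_0+q)\,d\nu+\e\le\Re\ip{h}{v}.$$
Now use $\Phi(y)\ge\Re y$ and take the supremum over $q$. The result is
$$\Re\Big(\ip{h}{P^+\nu}+\int q_0\,d\nu\Big)+M\|\nu\|+\e\le0,$$
which contradicts Lemma \ref{pairing}.
\end{proof}

We return to the setting of Section \ref{twosided}. For $g\in L^\infty(\CC)$ let
$$g^*(\z)=\operatorname*{ess\,lim\,sup}_{z\to\z}|g(z)|,\qquad\z\in\sph .$$
This function is upper semicontinuous. For $g\in\B$ it can be much larger than $|g^+|+|g^-|$, and the next lemma removes this defect by a small perturbation. Since the lemma will be iterated, its bounds must not deteriorate. For this purpose, call $a\in\B$ \textit{tame} if $\beta(a)<3$ and $\omega(a)<1$.

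\begin{lemma}\label{correction}
There is an absolute constant $L\ge1$ with the following property. If $a\in\B$ is tame, $b\in\B$ and $\|b\|\le1$, then there are tame $c_m\in\B$ with $\|c_m\|\le L$, such that $c_m\to b$ pointwise in $\Omega$, $\|Jc_m-Jb\|_\tau\to0$, and
$$\limsup_{m\to\infty}\int(c_m-a)^*\,d\tau\le2\|Jb-Ja\|_\tau .$$
\end{lemma}

\begin{proof}
Decompose $g=b-a$ as in \eqref{decomposition}. By \eqref{seminorms}, $\beta(g)<5$ and $\omega(g)<2$. So each $h_j/5$ satisfies \eqref{hypothesis} for some continuous $q_0$. Apply Lemma \ref{onesided} with $\e=\e_m=2^{-m}$. This gives functions $\psi_{jm}$, and we put
$$k_{jm}=\psi_{jm}h_j,\qquad r_{jm}=\K_j(k_{jm}-h_j),\qquad c_m=b+\sum_{j=1}^Nr_{jm}.$$
The exterior boundary values of $r_{jm}$ are bounded by $5(M+2)$, and its jump is bounded by $10$. Hence $\|r_{jm}\|\le5M+20$ and $c_m\in\B$.

Since $\|k_{jm}-h_j\|_2\le5\e_m$, the functions $r_{jm}$ tend to $0$ locally uniformly in $\sph\setminus K_j$. Thus $c_m\to b$ in $\Omega$. As the $K_j$ are disjoint, we also have $\|c_m\|\le L:=5M+22$ for large $m$. Because $\sum\e_m<\infty$, both boundary values of $r_{jm}$ tend to $0$ a.e.\ on $\Gamma_j$, and hence $\tau$-a.e.\ on $K_j$. By bounded convergence, $\|Jc_m-Jb\|_\tau\to0$.

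If $h_j^a$ and $h_j^b$ are the jumps of $a$ and $b$ on $R_j$, then the jump of $c_m$ is $h_j^a+\psi_{jm}(h_j^b-h_j^a)$. Therefore $\beta(c_m)\le\max(\beta(a),2)+5\e_m$. Next, the function
$$f_m:=c_m-a=g_0+\sum_{j=1}^N\K_jk_{jm}$$
satisfies $\omega(f_m)\le5\e_m$, so $\omega(c_m)\le\omega(a)+5\e_m$. It follows that $c_m$ is tame for large $m$, and we discard the initial terms.

It remains to estimate $f_m^*$. At $\tau$-a.e.\ point outside $K_1\cup\dots\cup K_N$ we have $f_m^*\to g^*=|g^-|$. Now let $\z\in K_j$, $j\ge1$. Near $\z$ we have $f_m=v+\K_jk_{jm}$ with $v$ analytic. The boundary values of $\K_jk_{jm}$ from the two sides are $Q+e$ and $Q+e+k_{jm}$, where $Q\in C(\Gamma_j)$ and $\|e\|\le5\e_m$. Since $\psi_{jm}$ vanishes off a compact set on which $h_j$ is continuous,
$$\limsup_{\Gamma_j\ni\xi\to\z}|k_{jm}(\xi)|\le(1+\e_m)|h_j(\z)|\le|h_j(\z)|+5\e_m .$$
On each side of $\Gamma_j$ the function $\K_jk_{jm}$ is the harmonic extension of its boundary values, and $\z$ is a regular boundary point. Consequently, for a.e.\ $\z\in K_j$,
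$$f_m^*(\z)\le|v(\z)+Q(\z)|+|h_j(\z)|+10\e_m\le|f_m^-(\z)|+|h_j(\z)|+15\e_m .$$
Here $f_m^-\to g^-$ and $h_j=g^+-g^-$ a.e.\ on $K_j$. We conclude that $\limsup_mf_m^*\le2(|g^+|+|g^-|)$ holds $\tau$-a.e.\ on $\sph$. The $f_m$ are uniformly bounded, so Fatou's lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Normal functionals satisfy \eqref{additive} by dominated convergence. Conversely, let $\phi$ satisfy \eqref{additive}. By the Hahn--Banach theorem, $\phi$ is given by a measure on the Stone--\v Cech compactification of $\Omega$. Let $\tau$ be the image in $\sph$ of its variation. Then
\begin{equation}\label{domination}
|\phi(f)|\le\int u\,d\tau\qquad\text{whenever }u\in C(\sph)\text{ and }|f|\le u\text{ in }\Omega .
\end{equation}
Form $\B$ and $J$ from this measure. Let $\G$ be the closure of
$$\{(b|\Omega,\,Jb):b\in\B,\ \|b\|\le1\}$$
with respect to locally uniform convergence in the first coordinate and the norm $\|\cdot\|_\tau$ in the second. This set is convex and balanced. We claim that
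\begin{equation}\label{claim}
|\phi(f)|\le3\|x\|_\tau,\qquad(f,x)\in\G .
\end{equation}

Fix $(f,x)\in\G$, a number $\e>0$, and a compact exhaustion $\{\Omega_n\}$ of $\Omega$. Put $a_0=0$, $u_0=0$, $p_{-1}=p_0=1$ and $H_0=f$. For $n\ge1$ we construct a tame $a_n\in\B$ with $\|a_n\|\le L$, a function $u_n\in C(\sph)$ with $0\le u_n\le2L$, and a function $H_n\in\HO$. Writing
$$p_n=\prod_{k=1}^n\Big(1-\frac{u_k}{4L}\Big),$$
we require that
\begin{enumerate}[(i)]
\item $|f-a_n|<2^{-n}$ on $\Omega_n$, and $\|x-Ja_n\|_\tau<2^{-n}\e$;
\item $|H_n-p_{n-1}(f-a_n)|<2^{-n}\e$ in $\Omega$;
\item $|a_n-a_{n-1}|\le u_n$ in $\Omega$, and $\int u_n\,d\tau<2\|x-Ja_{n-1}\|_\tau+2^{-n}\e$.
\end{enumerate}
Suppose that this has been done up to the index $n-1$. Apply Lemma \ref{correction} to $a=a_{n-1}$ and to each term $b$ of a sequence in the unit ball of $\B$ with $(b,Jb)\to(f,x)$. A diagonal choice gives tame $c_m$ with $\|c_m\|\le L$, $(c_m,Jc_m)\to(f,x)$, and
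$$\limsup_{m\to\infty}\int(c_m-a_{n-1})^*\,d\tau\le2\|x-Ja_{n-1}\|_\tau .$$
Take $a_n=c_m$ with $m$ large. Then (i) holds. The function $p_{n-1}$ is already fixed, so Lemma \ref{hankel} provides $H_n$ as in (ii). The upper semicontinuous function $(a_n-a_{n-1})^*$ is a decreasing limit of continuous functions bounded by $2L$, and one of these serves as $u_n$ in (iii).

Let $g_n=p_{n-1}(f-a_n)$ for $n\geq 0$. For $n\ge1$ we have
$$g_{n-1}-g_n=p_{n-2}(a_n-a_{n-1})+(p_{n-2}-p_{n-1})(f-a_n).$$
Since $|f-a_n|\le2L$, conditions (ii) and (iii) give
\begin{equation}\label{increments}
|H_{n-1}-H_n|\le p_{n-2}u_n+\tfrac12p_{n-2}u_{n-1}+3\cdot2^{-n}\e\qquad\text{in }\Omega .
\end{equation}
Now $p_{n-2}\le2p_{n-1}$, and
$$\sum_{n\ge1}p_{n-1}u_n=4L\sum_{n\ge1}(p_{n-1}-p_n)\le4L .$$
So $\sum|H_{n-1}-H_n|$ is bounded in $\Omega$. By (i) and (ii), $H_n\to0$ pointwise, which means that $f=\sum(H_{n-1}-H_n)$. We may therefore apply \eqref{additive}. Together with \eqref{domination} and \eqref{increments}, and then (i) and (iii), it yields
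$$|\phi(f)|\le\frac32\sum_{n\ge1}\int u_n\,d\tau+3\e\|\tau\|\le\frac32\big(2\|x\|_\tau+3\e\big)+3\e\|\tau\| .$$
Letting $\e\to0$ proves \eqref{claim}.

The weak-* topology is metrizable on bounded sets. By the Krein--\v Smulian theorem, it remains to show that if $\|f_n\|\le1/C_0$, $f_n\to0$ pointwise and $\phi(f_n)\to\lambda$, then $\lambda=0$.

By Proposition \ref{density}, each $f_n$ is the pointwise limit of a sequence in the unit ball of $\B$. The images of this sequence under $J$ are bounded in $L^2(\tau)\oplus L^2(\tau)$, so the Ces\`aro means of a subsequence converge in norm. Hence $(f_n,x_n)\in\G$ for some $x_n$, whose coordinates are bounded by $1$. For the same reason, the Ces\`aro means $(\tilde f_n,\tilde x_n)$ of a subsequence of these pairs converge to a pair $(0,x)\in\G$. Then $\frac12(\tilde f_n,\tilde x_n-x)\in\G$, and \eqref{claim} gives
$$|\lambda|=\lim_n|\phi(\tilde f_n)|\le3\lim_n\|\tilde x_n-x\|_\tau=0 .$$
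Thus $\phi$ is normal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary}]
In (i), $\phi$ is bounded by the uniform boundedness principle. Given $\{f_k\}$ as in \eqref{additive}, define $T:\ell^\infty\to\HO$ by $Tc=\sum c_kf_k$. The functionals $\phi_n\circ T$ are given by elements of $\ell^1$, and these form a weakly Cauchy sequence. As $\ell^1$ is weakly sequentially complete, $\phi\circ T$ is also given by an element of $\ell^1$. This implies \eqref{additive}, so $\phi$ is normal.

For (ii) we use the theorem of Godefroy and Talagrand \cite{gt} (see also \cite{survey}): if $X$ has property (X), then every linear isometry of $X^*$ onto a dual space is weak-* continuous. By Theorem \ref{main} the space $\N$ has property (X), and this property is unaffected by passing to an equivalent norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{several}]
Replace $\sph$ by $\overline\Omega$, and let $\B=A(\Omega)$ and $Jg=(g,g)$. If every element of $\B$ is called tame, then Lemma \ref{correction} holds trivially with $c_m=b$. We use two results from \cite{kerzman}. First, every $f\in\HO$ is a pointwise limit of functions in $A(\Omega)$ bounded by $C_\Omega\|f\|$. This replaces Proposition \ref{density}. Second, for each bounded smooth $\dbar$-closed $(0,1)$-form $\eta$ on $\Omega$, the equation $\dbar v=\eta$ has a solution whose H\"older norm of order $1/4$ is at most $C_\Omega\|\eta\|$.

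The second result gives Lemma \ref{hankel}. Indeed, we may take $p$ smooth and solve $\dbar v_n=f_n\dbar p$. Every subsequence of $\{v_n\}$ has a further subsequence converging uniformly to some $v$, and $\dbar v=0$. Along it, $pf_n-(v_n-v)\in\HO$ and $\|v_n-v\|\to0$. The proofs of Theorem \ref{main} and Corollary \ref{corollary} now apply without change.
\end{proof}

\end{document}
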